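\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Lone}[1]{\Vert #1\Vert_{L^{1}}}
\begin{document}

\title{Sharp stochastic stability and quadratic response of the classical
Lorenz flow under impulsive type forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the classical Lorenz flow under the impulsive random forcing of
Gianfelice and Vaienti, in which the vector field is redrawn from a family
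$\phi_\eta$ at each passage through a cross-section. For every smooth
finite-dimensional family and every noise law supported near zero, we prove
that the forced system has a unique physical measure. This measure is a
Lipschitz function of the noise law in the Wasserstein distance, and it has a
second order expansion in the moments of the noise. Thus noise of size
$\varepsilon$ changes the averages of smooth observables by $O(\varepsilon)$,
and by $O(\varepsilon^2)$ if it is centred. Both rates are optimal. Since the
noise law may be a Dirac mass, we also obtain linear and quadratic response of
the classical Lorenz attractor to deterministic perturbations.
\end{abstract}

\tableofcontents

\begin{description}
\item[AMS subject classification:] {\small 34F05, 37C30, 37C40, 37D45, 93E15.}
\item[Keywords and phrases:] {\small Lorenz'63 model, stochastic stability,
linear response, quadratic response, piecewise deterministic Markov processes,
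anisotropic Banach spaces.}
\end{description}

\part{Introduction, notations and results}

\section{The classical Lorenz flow}

Single trajectories of a turbulent system cannot be predicted over long times.
One therefore describes such a system by the long-time averages of its
observables, and asks how these averages react to a weak external force. The
standard test case is the convection model of Lorenz \cite{Lo},
\begin{equation}\label{L}
\dot Y=\phi_0(Y):=\bigl(10(Y_2-Y_1),\ 28Y_1-Y_2-Y_1Y_3,\
Y_1Y_2-\tfrac83Y_3\bigr).
\end{equation}
We use the following known properties of its flow $\Phi_0^t$.

\begin{description}
\item[L1] The Lorenz attractor $\Lambda$ is a compact attracting set whose only
equilibrium is the origin. It carries a continuous invariant splitting
$E^s\oplus E^{cu}$ into a line and a plane. The line $E^s$ is uniformly
exponentially contracted and is dominated by $E^{cu}$, area in $E^{cu}$ is
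uniformly exponentially expanded, and $\phi_0\in E^{cu}$
(\cite{Tu}, \cite{MPP}, \cite[Lemma 6.1]{AP}).

\item[L2] There is an invariant probability measure $\mu_0$ with support
$\Lambda$ such that $\frac1T\int_0^Tf(\Phi_0^tY)\,dt\to\mu_0(f)$ for Lebesgue
almost every $Y$ in a neighborhood of $\Lambda$ and all continuous $f$
(\cite{Tu}, \cite{APPV}).
\end{description}

\subsection{Stability of the physical measure}

\subsubsection{Statistical stability}

Continuity of the physical measure under deterministic perturbations was
studied in \cite{GMPV}, \cite{AS}, \cite{BR}, continuity of the variance in
\cite{BMR}, and deterministic impulses in \cite{AB1}. For Lorenz-like skew
product maps sharing a contracting foliation, \cite{GaL} gives the modulus of
continuity $\varepsilon|\log\varepsilon|$.

\subsubsection{Linear response}

Differentiability of the physical measure, or \emph{linear response}, holds for
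uniformly hyperbolic systems \cite{Ru}, \cite{GoL}, \cite{BL} and for some
partially hyperbolic or discontinuous ones \cite{Do}, \cite{AB2}, \cite{Ca}.
For piecewise expanding maps even Lipschitz dependence can fail \cite{Ba},
\cite{LS}. For (\ref{L}), linear response was observed numerically in
\cite{Re}, \cite{Lu}, but to our knowledge it has not been proved.

The closest rigorous result is due to Bahsoun and Galatolo \cite{BG}. They
discovered that a sufficiently sharp cusp restores linear response for
tent-like interval maps, and they suggested that this might be relevant to
Lorenz flows. Further results on interval maps with a cusp, deterministic and
random, are in \cite{Ol}, \cite{ORR}.

\subsubsection{Random perturbations}

Diffusive perturbations of geometric and of contracting Lorenz flows are treated
in \cite{Ki} and \cite{Me}, and response for random interval maps in
\cite{BRS}. Our starting point is the main theorem of Gianfelice and Vaienti
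\cite{GV}, reviewed in \cite{Gi}. It states that under impulsive noise of size
$\varepsilon$ the time averages are described by a measure $\mu_\varepsilon$
which tends to $\mu_0$ as $\varepsilon\downarrow0$. It gives no rate. It also
rests on a list of hypotheses on one-dimensional quotient maps, one of which is
that the transition probabilities have densities.

\section{Physical motivation}

In \cite{Pa}, \cite{CMP}, weak forcing of a chaotic system such as (\ref{L})
serves as a model of the human influence on climate. Stochastic stability says
that weak forcing changes the statistics little. To use the model one also
needs the size of the change and the features of the forcing that determine it.
We show that at first order only the mean of the forcing matters, and that its
fluctuations enter at second order through their covariance.

\subsection{Random perturbations of impulsive type}

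By a \emph{Poincar\'e section} we mean a compact smooth surface with boundary
$\cM\subset\R^3$, diffeomorphic to a subset of the plane and transverse to
$\phi_0$, such that $\partial\cM\cap\Lambda=\emptyset$ and every orbit in
$\Lambda\setminus\{0\}$ meets $\cM$. Such a section is provided by \cite{Tu};
see Section \ref{PS}.

Let $\phi_\eta(Y)$ be a family of vector fields through $\phi_0$, of class
$C^\infty$ in $(\eta,Y)\in\R^N\times\R^3$, with flows $\Phi^t_\eta$. Let
$\eta_0,\eta_1,\dots$ be independent with law $\lambda$. The process
$\mathfrak u_t(Y)$ of \cite{GV} starts at $Y$ and follows $\phi_{\eta_0}$ until
the first positive time at which it lies on $\cM$. It then follows
$\phi_{\eta_1}$ until the next such time, and so on. We write
\[
m_i=\int\eta^i\,d\lambda,\qquad m_{ij}=\int\eta^i\eta^j\,d\lambda
\]
for the moments of the coordinates of $\eta$, and
$\mathbf W(\mu,\mu')=\sup_{\operatorname{Lip}f\le1}|\mu(f)-\mu'(f)|$ for the
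Wasserstein distance.

\begin{theorem}\label{main}
For every such section and family there are a neighborhood $U$ of $\Lambda$,
constants $\varepsilon_0,C>0$ and bounded linear functionals
$\mathcal R_i,\mathcal S_{ij},\mathcal T_{ij}$ on $C^3$ such that the following
holds for all probability measures $\lambda,\lambda'$ on
$\{|\eta|\le\varepsilon_0\}$.
\begin{enumerate}
\item[(i)] There is a probability measure $\mu_\lambda$ on $\overline U$ such
that, for Lebesgue almost every $Y\in U$, almost surely,
\[
\lim_{T\to\infty}\frac1T\int_0^Tf(\mathfrak u_t(Y))\,dt=\mu_\lambda(f)
\quad\text{for all continuous }f .
\]
\item[(ii)] $\mathbf W(\mu_\lambda,\mu_{\lambda'})\le
C\,\mathbf W(\lambda,\lambda')$. In particular
$\mathbf W(\mu_\lambda,\mu_0)\le C\int|\eta|\,d\lambda$.
\item[(iii)] For every $f\in C^3$,
\begin{multline*}
\Bigl|\mu_\lambda(f)-\mu_0(f)-\sum_im_i\mathcal R_i(f)
-\sum_{i,j}\bigl(m_{ij}\mathcal S_{ij}(f)+m_im_j\mathcal T_{ij}(f)\bigr)\Bigr|\\
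\le C\|f\|_{C^3}\int|\eta|^3d\lambda .
\end{multline*}
\end{enumerate}
\end{theorem}

The coefficients are given in (\ref{coef}). For $\lambda=\delta_\eta$ the
process is the flow of $\phi_\eta$, and $\mu_\eta:=\mu_{\delta_\eta}$ is its
physical measure.

\begin{corollary}\label{LR}
Near $\eta=0$ the map $\eta\mapsto\mu_\eta$ is Lipschitz for $\mathbf W$. For
every $f\in C^3$, the function $\eta\mapsto\mu_\eta(f)$ is twice differentiable
there, with Lipschitz second derivatives. This applies in particular to the
three parameters of the Lorenz equations near $(10,28,8/3)$.
\end{corollary}

Theorem \ref{main} asks for more smoothness than \cite{GV}, where the fields
are only required to be $C^2$. It covers smooth additive forcings
$\phi_0+\eta Hg$, with $H$ a vector and $g$ a function, which are the
motivating examples there. It assumes nothing about quotient maps or about the
regularity of $\lambda$. In Section \ref{CF} we show that the rates are
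optimal, and that in this generality (i) fails for bounded measurable $f$.

\section{Structure of the paper and results}

The stable foliation of the return map $R_\eta$ moves with $\eta$, and its
known regularity is less than $C^2$ \cite{AM}. We therefore work on $\cM$
itself and never pass to a quotient. The proof has five steps.

\begin{itemize}
\item[\textbf{Step 1}] Near its singular curve, $R_\eta$ is
$(x,y)\mapsto(|x|^\alpha,|x|^\beta y)$ up to coordinate changes that are smooth
in $\eta$. For (\ref{L}) we have $\beta>8\alpha$. This gives a family of $C^8$
unstable curves preserved by all the $R_\eta$.

\item[\textbf{Step 2}] A smooth density on such a curve is sent to one that
vanishes like $u^{1/\alpha-1}$ at the tip of the image. For (\ref{L}) we have
$4\alpha<1$, so four integrable derivatives survive the cut.

\item[\textbf{Step 3}] Testing functions against these densities defines spaces
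$\cB_3,\dots,\cB_0$. On them the operators $F\mapsto F\circ R_\eta$ satisfy a
uniform Lasota--Yorke inequality, and each derivative in $\eta$ lowers the index
by one.

\item[\textbf{Step 4}] Using L2, we solve the Poisson equation of the imbedded
Markov chain in $\cB_1,\cB_2,\cB_3$, uniformly in $\lambda$.

\item[\textbf{Step 5}] The Poisson equation gives both the law of large numbers
and the expansion.
\end{itemize}

Step 1 closes Part I, Steps 2--4 form Part II, and Step 5 is Part III. The
appendix contains the elementary geometry of the section.

The mechanism of Step 2 is the one found in dimension one in \cite{BG}. The
norms are modeled on those of Gou\"ezel and Liverani \cite{GoL}, with unstable
curves in place of stable ones and with Sobolev test functions. The use of
curves with densities in response problems goes back to Dolgopyat \cite{Do}.
Step 4 is a variant of the argument of Keller and Liverani \cite{KL}.

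\section{Notations}

We identify $\cM$ with a subset of $\R^2$ and put $K=\Lambda\cap\cM$. Norms of
observables $f$ are taken on a fixed closed ball containing $U$. The symbol
$\partial_\eta^l$ stands for any partial derivative of order $l$ in $\eta$.
Constants $C$ may change from line to line. They are independent of $\eta$, of
$\lambda$ and of the curves considered, and they remain valid when
$\varepsilon_0$ is decreased.

For a compact interval $I$ and $1\le m\le4$, let $W_m(I)$ be the space of
$\varphi\in W^{m,1}(\R)$ vanishing outside $I$, with the norm
\[
|\varphi|_m=\Lone{\varphi^{(m)}}+A\Lone{\varphi}.
\]
The constant $A\ge1$ is fixed after Proposition \ref{transport}. On $\R$ we have
$\|\varphi\|_\infty\le\Lone{\varphi'}$ and, for every $\delta>0$,
\begin{equation}\label{interp}
\Lone{\varphi^{(b)}}\le\delta\Lone{\varphi^{(m)}}+C_\delta\Lone{\varphi},
\qquad b<m .
\end{equation}
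So $|\cdot|_m$ is equivalent to the $W^{m,1}$ norm, uniformly in $I$. Finally,
$\varrho_\delta$ is a standard mollifier of radius $\delta$ on $\R$ or $\R^2$.

\section{The perturbed vector fields and the associated Poincar\'e maps}

\subsection{The field $\phi_\eta$ near the equilibrium}

The eigenvalues of $D\phi_0(0)$ are $\sigma_1,-\sigma_2,-\sigma_3$, where
\[
\sigma_1=\tfrac12(\sqrt{1201}-11),\qquad\sigma_2=\tfrac12(\sqrt{1201}+11),
\qquad\sigma_3=\tfrac83 .
\]
They are nonresonant. Indeed, suppose that $n_1\sigma_1-n_2\sigma_2-n_3\sigma_3$,
with integers $n_i\ge0$, equals the first, second or third eigenvalue. The
irrational parts force $n_1-n_2=1,-1,0$ respectively. The rational parts then
give $11n_2+\frac83n_3=0$, $11n_1+\frac83n_3=0$ or $11n_1+\frac83n_3=\frac83$.
In each case $n_1+n_2+n_3=1$.

We use Sternberg's theorem with parameters \cite{IY}: \emph{for every finite
$r$, a $C^\infty$ finite-parameter deformation of a nonresonant hyperbolic
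equilibrium is locally conjugate to a family of linear fields, by a change of
coordinates that is $C^r$ jointly in the point and the parameter.} We take
$r=20$. The eigenvalues are simple, so for small $\eta$ we get coordinates $\xi$
in which $\phi_\eta$ is
\begin{equation}\label{lin}
\dot\xi=\bigl(\sigma_1(\eta)\xi_1,\,-\sigma_2(\eta)\xi_2,\,
-\sigma_3(\eta)\xi_3\bigr).
\end{equation}
Put $\alpha=\sigma_3/\sigma_1$ and $\beta=\sigma_2/\sigma_1$. At $\eta=0$ these
are $0.2254\ldots$ and $1.930\ldots$ Hence, for small $\eta$,
\begin{equation}\label{gap}
1-4\alpha\ge c,\qquad\beta-8\alpha\ge c,\qquad c:=1/20 .
\end{equation}

\subsection{The Poincar\'e map $R_\eta$}

Let $\tau_\eta$ and $R_\eta$ be the first return time and map of $\phi_\eta$ on
$\cM$, and let $\Gamma_\eta$ be the set of points that never return. By
transversality, $\tau_\eta\ge\tau_*>0$ for small $\eta$. The following
description is essentially standard. We prove it in the appendix because we
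need it uniformly in $\eta$.

\begin{proposition}\label{geom}
There are $\varepsilon_0>0$, $\theta\in(0,1)$, an arbitrarily small open
neighborhood $U$ of $\Lambda$, and open sets
$V_0,\dots,V_L\subset\cM\setminus\partial\cM$ covering the closure of
$\cO:=U\cap\cM$, with the following properties for $|\eta|\le\varepsilon_0$.
\begin{description}
\item[G1] $U$ is forward invariant under $\Phi_\eta^t$, and almost every point
of $U$ reaches $\cO$. The set $R_\eta(\cO\setminus\Gamma_\eta)$ lies in a fixed
compact set $\cO^-\subset\cO$.

\item[G2] On a neighborhood of $\overline V_0$, $R_\eta$ and $\tau_\eta$ are
smooth jointly in the point and $\eta$.

\item[G3] For each $i\ge1$ there are a chart
$H_\eta=(x,y):V_i\to\{|x|<e^{-1},|y|<1\}$ and embeddings $G_\eta^\pm$ of a
neighborhood of $0\in\R^2$ into $\cM$ such that $\Gamma_\eta\cap V_i=\{x=0\}$
and
\[
R_\eta=G_\eta^\pm\circ S_\eta\circ H_\eta\ \text{ on }\{\pm x>0\},\qquad
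S_\eta(x,y)=(u,v):=(|x|^\alpha,|x|^\beta y).
\]
The maps $H_\eta,G^\pm_\eta$ and their inverses are bounded in $C^{20}$,
jointly in the point and $\eta$.

\item[G4] Near $\overline\cO$ there are a smooth Riemannian metric and
continuous fields of closed cones $\cC^-,\cC$, all independent of $\eta$, with
$\cC^-\setminus\{0\}\subset\operatorname{int}\cC$. At every point of
$\cO\setminus\Gamma_\eta$, every unit vector $e\in\cC$ satisfies
\[
DR_\eta e\in\cC^-,\qquad J:=|DR_\eta e|\ge\theta^{-1},\qquad
|\det DR_\eta|\le\theta J
\]
in this metric. In each chart $H_\eta$, the vectors of $\cC$ have uniformly
bounded slope $dy/dx$.
\end{description}
\end{proposition}

Fix nonnegative $\psi_i\in C_c^\infty(V_i)$ with $\sum\psi_i=1$ on
$\overline\cO$. Fix a nonnegative $\chi\in C_c^\infty(-1,1)$ whose integer
translates sum to $1$, and put
$\chi_j^\pm(x)=\mathbf 1_{\{\pm x>0\}}\chi(j+\log|x|)$. The functions
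\begin{equation}\label{part}
\psi_0,\qquad\psi_i\cdot(\chi_j^\pm\circ H_\eta)\quad(1\le i\le L,\ j\ge1)
\end{equation}
form a partition of unity on $\cO\setminus\Gamma_\eta$.

\subsection{Admissible curves}

Let $\gamma:I\to\cO$ be a $C^8$ curve on a compact interval, with unit speed in
the metric of G4 and with geodesic curvature $\kappa$. Given constants
$B_0,\dots,B_6$, we call $\gamma$ \emph{admissible} if $\gamma'\in\cC$ and
$|\kappa^{(r)}|\le B_r$ for $0\le r\le6$. We call it \emph{strictly admissible}
if it lies in $\cO^-$, $\gamma'\in\cC^-$ and $|\kappa^{(r)}|\le B_r-1$. There is
no condition on its length. Images and translates of curves are understood to
be reparametrized by arclength.

\begin{lemma}\label{curves}
The $B_r$ can be chosen so that:
\begin{enumerate}
\item[(a)] $R_\eta$ sends admissible curves disjoint from $\Gamma_\eta$ to
strictly admissible curves;
\item[(b)] straight segments in $\cO$ tangent to $\cC$ are admissible;
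\item[(c)] for some $\delta_*>0$, all translates of strictly admissible curves
by vectors of length at most $\delta_*$ are admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $C_r$ for constants that may depend on $B_0,\dots,B_{r-1}$ but not on
$B_r$. Let $\Psi$ be a local diffeomorphism such that $\Psi$ and its local
inverses are bounded in $C^8$, and let $J=|D\Psi\gamma'|$. The curvature of
$\Psi\circ\gamma$ is $\pm J^{-3}(\det D\Psi)\kappa$ plus a function of
$(\gamma,\gamma')$. Differentiating $r$ times in the new arclength gives
\begin{equation}\label{curv}
|\tilde\kappa^{(r)}|\le|\det D\Psi|\,J^{-3-r}|\kappa^{(r)}|+C_r .
\end{equation}

Consider an admissible curve in $V_i$, $i\ge1$, say on the side $x>0$. By G4
and (\ref{curv}), its image under $H_\eta$ is a graph $y=g(x)$ with
$|g|,|g'|\le C$ and $|g^{(r+2)}|\le CB_r+C_r$. Here $C$ depends on none of the
$B$'s. The image of this graph under $S_\eta$ is the graph of
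$\tilde g(u)=u^{\beta/\alpha}g(u^{1/\alpha})$. By (\ref{gap}),
\begin{equation}\label{graph}
|\tilde g^{(a)}(u)|\le Cu^{\beta/\alpha-a}\|g\|_{C^a}\le Cx^{c}\|g\|_{C^a},
\qquad a\le8 .
\end{equation}
Applying (\ref{curv}) to $G_\eta^+$, we find that the image under $R_\eta$
satisfies $|\tilde\kappa^{(r)}|\le Cx^cB_r+C_r$.

Choose $x_*$ with $Cx_*^c\le\theta$. On $V_0$, and on $V_i\cap\{|x|\ge x_*\}$,
we can apply (\ref{curv}) to $R_\eta$ itself and use G4. Thus
$|\tilde\kappa^{(r)}|\le\theta B_r+C_r$ everywhere. Choose $B_0,B_1,\dots$ in
turn so large that $\theta B_r+C_r\le B_r-1$ and that (b) holds. Then (a)
follows from G1 and G4. Finally, $\kappa^{(r)}$ is a smooth function of the
position and the first eight derivatives of the curve, so (c) follows by
uniform continuity.
\end{proof}

\part{The imbedded Markov chain}

\section{The associated Banach spaces}

A \emph{framed curve} is a $C^8$ curve $\gamma:I\to\R^2$ together with a $C^7$
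vector field $n$ along it such that $\det(\gamma',n)\ne0$. Admissible curves
are framed by a unit normal. For smooth $F$ put
\[
\langle F,\varphi\rangle_\gamma^k=
\int_ID^kF(\gamma(s))[n(s),\dots,n(s)]\,\varphi(s)\,ds .
\]
For $q\ge1$, $k+q\le4$ and $0\le p\le3$ define
\begin{gather*}
N_{k,q}(F)=\sup\bigl\{|\langle F,\varphi\rangle_\gamma^k|:\
\gamma\text{ admissible},\ \varphi\in W_{k+q}(I),\ |\varphi|_{k+q}\le1\bigr\},\\
\|F\|_p=\max_{0\le k\le p}N_{k,4-p}(F).
\end{gather*}
Let $\cB_p$ be the completion of $C^\infty(\R^2)$, modulo null elements, for
$\|\cdot\|_p$. Clearly $\|F\|_p\le C\|F\|_{C^p}$, so $C^p$ functions define
elements of $\cB_p$. Also $\|F\|_{p-1}\le C\|F\|_p$. We use the resulting maps
$\cB_p\to\cB_{p-1}$ without mention; their injectivity is not needed.

By Lemma \ref{curves}(b), $\cO$ is locally foliated by parallel admissible
segments. Fubini's theorem then gives
\begin{equation}\label{fub}
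\Bigl|\int Fh\,dz\Bigr|\le C\|h\|_{C^4}\|F\|_0
\end{equation}
for $h$ supported in any fixed compact subset of $\cO$.

\subsection{Smooth changes of variables}

\begin{lemma}\label{smooth}
Let $(\gamma,n)$ and $(\tilde\gamma,\tilde n)$ be framed curves, and let $\Psi$
be a $C^7$ local diffeomorphism with $\Psi\circ\gamma=\tilde\gamma\circ t$ for a
change of parameter $t$. Let $\cD$ be a differential operator of order at most
$d$ with $C^7$ coefficients. If $q\ge1$, $k+d+q\le4$ and
$\varphi\in W_{k+d+q}$, there are $\tilde\varphi_l\in W_{l+q}$ such that, for
all smooth $F$,
\[
\langle\cD(F\circ\Psi),\varphi\rangle_\gamma^k
=\sum_{l\le k+d}\langle F,\tilde\varphi_l\rangle_{\tilde\gamma}^l,\qquad
|\tilde\varphi_l|_{l+q}\le C|\varphi|_{k+d+q}.
\]
The constant depends only on bounds for the data in the stated classes and on
lower bounds for $|\det D\Psi|$, $|\det(\gamma',n)|$ and
$|\det(\tilde\gamma',\tilde n)|$. If $d=0$ and $\cD$ is multiplication by $w$,
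then
\begin{equation}\label{top}
\tilde\varphi_k=\Bigl(\frac{(w\circ\gamma)\,\varsigma^k\varphi}{|t'|}\Bigr)
\circ t^{-1},\qquad\text{where }D\Psi\,n\in\varsigma\tilde n+\R\tilde\gamma' .
\end{equation}
\end{lemma}

\begin{proof}
Let $X(t,r)=\tilde\gamma(t)+r\tilde n(t)$ and $\hat F=F\circ X$, so that
$\partial_r^l\hat F(t,0)=D^lF(\tilde\gamma)[\tilde n,\dots,\tilde n]$. Locally
$F\circ\Psi=\hat F\circ\Theta$, where $\Theta=X^{-1}\circ\Psi$ is $C^7$. By the
chain rule, the integrand on the left is
\[
\varphi(s)\sum_{a+l\le k+d}c_{a,l}(s)\,(\partial_t^a\partial_r^l\hat F)(t(s),0).
\]
The $c_{a,l}$ are polynomials in $n$ and in derivatives of order at most three
of $\Theta$ and of the coefficients of $\cD$. They are therefore bounded in
$C^4$. Change variables and integrate by parts. There are no boundary terms,
and we obtain
\[
\tilde\varphi_l=\sum_{a\le k+d-l}(-\partial_t)^a
\bigl[(c_{a,l}\varphi/|t'|)\circ t^{-1}\bigr].
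\]
This gives the bound. For $d=0$ we have $c_{0,k}=(w\circ\gamma)\varsigma^k$.
\end{proof}

Taking $\Psi$ to be the identity, we get
\begin{equation}\label{diff}
\|\cD F\|_{p-d}\le C\|F\|_p,\qquad d\le p\le3 .
\end{equation}

\subsection{The passage near the equilibrium}

Fix a chart $V_i$ with $i\ge1$, and a sign. Let $\cD$ have order at most $d$,
with coefficients bounded in $C^7$ and supported in
$\operatorname{supp}\psi_i$. We say that $w(x,y)$ is a \emph{weight of level
$j$ and size $M$} if it is supported in $\{e^{-j-1}\le\pm x\le e^{-j+1}\}$ and
$|(x\partial_x)^a\partial_y^bw|\le M$ for $a+b\le7$. The next lemma is the main
estimate of the paper.

\begin{lemma}\label{sing}
(a) Let $w$ be such a weight, and put
\[
TF=\cD\bigl[(w\cdot F\circ G_\eta^\pm\circ S_\eta)\circ H_\eta\bigr].
\]
Let $\gamma$ be admissible, $q\ge1$, $k+d+q\le4$ and $\varphi\in W_{k+d+q}$.
There are finitely many strictly admissible curves $\gamma_\iota$, images under
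$R_\eta$ of disjoint arcs of $\gamma$, and functions
$\varphi_{\iota,l}\in W_{l+q}$, such that for all smooth $F$
\[
\langle TF,\varphi\rangle_\gamma^k=\sum_\iota\sum_{l\le k+d}
\langle F,\varphi_{\iota,l}\rangle_{\gamma_\iota}^l,\qquad
\sum_\iota|\varphi_{\iota,l}|_{l+q}\le CMe^{-cj}|\varphi|_{k+d+q}.
\]
In particular $\|TF\|_{p-d}\le CMe^{-cj}\|F\|_p$ for $d\le p\le3$. If $\cD$ is
multiplication by $\psi_i$, then $\varphi_{\iota,k}$ is given by (\ref{top}) for
the map $R_\eta$ and the multiplier $\psi_i\cdot(w\circ H_\eta)$.

(b) If $E(x,y)$ is $C^3$ and vanishes for $|x|\ge\delta$, then for $d\le p\le3$
\[
\|\cD(E\circ H_\eta)\|_{p-d}\le C\delta\max_{l\le p}\|\partial_y^lE\|_\infty .
\]
\end{lemma}

\begin{proof}
Multiply $\varphi$ by $\tilde\psi\circ\gamma$, where
$\tilde\psi\in C_c^\infty(V_i)$ equals $1$ on $\operatorname{supp}\psi_i$. The
product is supported in finitely many components of $\gamma^{-1}(V_i)$, and its
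norm is the sum of the norms of its restrictions to them. So we may assume that
$\gamma$ lies in $V_i$.

Then $H_\eta\gamma$ is a graph $y=g(x)$ with $\|g\|_{C^8}\le C$. Frame it by
$\partial_y$. Lemma \ref{smooth} gives
\begin{equation}\label{entry}
\langle\cD(E\circ H_\eta),\varphi\rangle_\gamma^k
=\sum_{l\le k+d}\int\partial_y^lE(x,g(x))\,\varphi_l(x)\,dx,\qquad
|\varphi_l|_{l+q}\le C|\varphi|_{k+d+q}.
\end{equation}
No derivative in $x$ falls on $E$. Since
$\|\varphi_l\|_\infty\le C|\varphi_l|_{l+q}$, this proves (b).

For (a), take the sign $+$, and put $\tilde F=F\circ G_\eta^+$ and
$E=w\cdot\tilde F\circ S_\eta$. Then
\[
\partial_y^lE=\sum_{l'\le l}\binom l{l'}x^{\beta l'}\,
\partial_y^{l-l'}w\cdot(\partial_v^{l'}\tilde F)\circ S_\eta .
\]
After the substitution $u=x^\alpha$, the sum (\ref{entry}) consists of terms
$\int\partial_v^{l'}\tilde F(u,\tilde g(u))\,\tilde\varphi(u)\,du$, with
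$\tilde g$ as in (\ref{graph}) and
\[
\tilde\varphi(u)=h(x)\varphi_l(x)\frac{dx}{du},\qquad
h(x)=\binom l{l'}x^{\beta l'}\partial_y^{l-l'}w(x,g(x)).
\]
Put $\delta=e^{-j}$. The function $h$ is supported in
$I_j=[\delta/e,e\delta]$, and $|(x\partial_x)^ah|\le CM$ for $a\le4$. Since
$u\partial_u=\alpha^{-1}x\partial_x$ and $dx/du$ is a multiple of a power of
$u$, for $a\le l+q$ we have
\[
|\tilde\varphi^{(a)}(u)|\le CM\,\mathbf 1_{I_j}(x)\,u^{-a}\,\frac{dx}{du}
\sum_{b\le a}x^b|\varphi_l^{(b)}(x)| .
\]
Integrate this, using the sup norm of $\varphi_l$ for the term $b=0$:
\[
\Lone{\tilde\varphi^{(a)}}\le CM\delta^{-a\alpha}
\Bigl(\delta\|\varphi_l\|_\infty+\sum_{1\le b\le a}\delta^b
\Lone{\varphi_l^{(b)}}\Bigr)\le CM\delta^{1-4\alpha}|\varphi_l|_{l+q}.
\]
By (\ref{gap}), $|\tilde\varphi|_{l'+q}\le CMe^{-cj}|\varphi|_{k+d+q}$.

By (\ref{graph}) the graph of $\tilde g$, framed by $\partial_v$, is bounded in
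$C^8$ uniformly in $j$. Its image under $G_\eta^+$ is strictly admissible by
Lemma \ref{curves}. Applying Lemma \ref{smooth} to $G_\eta^+$ gives the stated
decomposition. For the last assertion, note that (\ref{top}) holds at each of
the three stages, with $\varsigma=x^\beta$ for $S_\eta$, and that both
$\varsigma$ and $t'$ are multiplicative under composition.
\end{proof}

On $V_0$, the same localization and Lemma \ref{smooth} give the conclusions of
(a) for $F\mapsto\cD(F\circ R_\eta)$, with a constant in place of $CMe^{-cj}$.

\section{The transition operators}

Define $P_\eta F=\sum_ww\cdot F\circ R_\eta$, where $w$ runs over the partition
(\ref{part}). By Lemma \ref{sing}(a), the series converges in operator norm on
each $\cB_p$, uniformly in $\eta$. Lemma \ref{sing}(b), applied to
$E=1-\sum_{j\le j_0}(\chi_j^++\chi_j^-)$ with $j_0\to\infty$, shows that
$P_\eta1=1$ in $\cB_p$.

\begin{remark}\label{repr}
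These series have their expected pointwise meaning. For a Borel function $F$ put
$\|F\|_*=\sup\int|F(\gamma(s))\varphi(s)|\,ds$, over admissible $\gamma$ and
$|\varphi|_4\le1$. This dominates $\|F\|_0$ and, as in (\ref{fub}), the local
$L^1$ norms on $\cO$. Say that $F$ \emph{represents} an element of $\cB_0$ if
some sequence of smooth functions tends to $F$ for $\|\cdot\|_*$ and to that
element in $\cB_0$. The functionals (\ref{fub}) of that element are then
ordinary integrals of $F$.

For $k=d=0$, the proof of Lemma \ref{sing} is a plain change of variables, so
its bounds also hold for $\|\cdot\|_*$. An admissible curve meets $\Gamma_\eta$
in a null set. Hence, if $F$ represents an element, then $F\circ R_\eta$
represents its image under $P_\eta$. The same reasoning applies to the other
series built below from (\ref{part}).
\end{remark}

\subsection{The Lasota--Yorke inequality}

Fix $\theta_1\in(\theta,1)$.

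\begin{proposition}\label{transport}
Let $\gamma$ be admissible, $q\ge1$, $m=k+q\le4$ and $\varphi\in W_m$. There
are countably many strictly admissible curves $\gamma_\iota$ and functions
$\varphi_{\iota,l}$ such that
\[
\langle P_\eta F,\varphi\rangle_\gamma^k=\sum_\iota\sum_{l\le k}
\langle F,\varphi_{\iota,l}\rangle_{\gamma_\iota}^l,\qquad
\sum_\iota|\varphi_{\iota,l}|_{l+q}\le C|\varphi|_m .
\]
Moreover, with $C'$ independent of $A$,
\begin{equation}\label{dens}
\sum_\iota\Lone{\varphi_{\iota,k}}\le\theta^k\Lone{\varphi},\qquad
\sum_\iota\Lone{\varphi_{\iota,k}^{(m)}}\le
\theta_1\Lone{\varphi^{(m)}}+C'\Lone{\varphi}.
\end{equation}
\end{proposition}

\begin{proof}
Summing Lemma \ref{sing}(a) over the partition gives the decomposition, with
$\varphi_{\iota,k}=((w\circ\gamma)\varsigma^k\varphi/J)\circ t^{-1}$. The frames
are unit normals, so $|\varsigma|=|\det DR_\eta|/J\le\theta$. The functions $w$
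are nonnegative and sum to one. This gives the first bound in (\ref{dens}).

In the second sum, the levels $j>j_0$ contribute at most
$Ce^{-cj_0}(\Lone{\varphi^{(m)}}+\Lone{\varphi})$, by Lemma \ref{sing}(a) with
$A=1$. Fix $j_0$ with $Ce^{-cj_0}\le(\theta_1-\theta)/2$. On the supports of the
finitely many remaining $w$, the map $R_\eta$ has bounded derivatives. By the
Leibniz rule these $w$ contribute at most
\[
\sum_w\int(w\circ\gamma)J^{-m}|\varphi^{(m)}|\,ds
+C\sum_{b<m}\Lone{\varphi^{(b)}}
\le\theta\Lone{\varphi^{(m)}}+C\sum_{b<m}\Lone{\varphi^{(b)}}.
\]
Now apply (\ref{interp}).
\end{proof}

We fix $A\ge\max\{1,C'/(\theta_1-\theta)\}$. For $k\ge1$, (\ref{dens}) then
gives $\sum_\iota|\varphi_{\iota,k}|_m\le\theta_1|\varphi|_m$, and hence
\begin{equation}\label{tri}
N_{k,q}(P_\eta F)\le\theta_1N_{k,q}(F)+C\sum_{l<k}N_{l,q}(F),\qquad k\ge1 .
\end{equation}

\begin{proposition}\label{LY}
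Let $\rho=\theta_1^{1/4}$. For $0\le p\le3$ and every product
$\Pi_n=P_{\eta_1}\cdots P_{\eta_n}$,
\[
\|\Pi_nF\|_p\le C\rho^n\|F\|_p+C\|F\|_0 .
\]
\end{proposition}

\begin{proof}
Iterating Proposition \ref{transport} with $k=0$ gives, for $1\le q\le4$,
\begin{equation}\label{it}
|\langle\Pi_nF,\varphi\rangle_\gamma^0|\le
\bigl(\theta_1^n\Lone{\varphi^{(q)}}+C\Lone{\varphi}\bigr)N_{0,q}(F).
\end{equation}
This settles $p=0$.

Let $p\ge1$, $q=4-p$, $|\varphi|_q\le1$ and $0<\delta\le1$. Let $I'$ be the set
of points of $I$ at distance more than $\delta$ from its endpoints, and put
$\varphi_\delta=(\varphi\mathbf 1_{I'})*\varrho_\delta\in W_4(I)$. Taylor's
formula at the endpoints gives $\int_{I\setminus I'}|\varphi|\le C\delta^q$.
Comparing $\varphi_\delta$ with $\varphi*\varrho_\delta$, we get
\[
\Lone{\varphi-\varphi_\delta}\le C\delta,\qquad
\Lone{\varphi_\delta^{(q)}}\le C,\qquad
\Lone{\varphi_\delta^{(4)}}\le C\delta^{-4}.
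\]
Apply (\ref{it}) to $\varphi-\varphi_\delta$ with index $q$, and to
$\varphi_\delta$ with index $4$. The choice $\delta=\rho^n$ yields
\[
N_{0,q}(\Pi_nF)\le C\rho^nN_{0,q}(F)+C\|F\|_0 .
\]
Since $\theta_1<\rho$, the bounds for $N_{k,q}(\Pi_nF)$, $k=1,\dots,p$, follow
in turn by iterating (\ref{tri}).
\end{proof}

\subsection{Dependence on the noise parameter}

For $f\in C^\infty(\R^3)$ define the induced observable
\[
F_\eta^f(z)=\int_0^{\tau_\eta(z)}f(\Phi_\eta^tz)\,dt .
\]
As an element of $\cB_p$ it is the series $\sum_wwF_\eta^f$, whose convergence
is part of the next proposition.

\begin{proposition}\label{param}
Let $0\le l\le p\le3$, $F\in\cB_p$ and $f\in C^\infty$. The maps
$\eta\mapsto P_\eta F$ and $\eta\mapsto F_\eta^f$ are of class $C^l$ with values
in $\cB_{p-l}$, and
\[
\|\partial_\eta^lP_\eta F\|_{p-l}\le C\|F\|_p,\qquad
\|\partial_\eta^lF_\eta^f\|_{p-l}\le C\|f\|_{C^p}.
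\]
\end{proposition}

\begin{proof}
By density we may take $F$ smooth. Each term of the two series is then $C^{20}$
jointly in the point and $\eta$. So it suffices to find summable bounds for the
derivatives of the terms.

For a family of local diffeomorphisms $\Psi_\eta$, the function
$\partial_\eta(E\circ\Psi_\eta)$ is the derivative of $E\circ\Psi_\eta$ along
the vector field $(D\Psi_\eta)^{-1}\partial_\eta\Psi_\eta$. By induction,
\begin{equation}\label{move}
\partial_\eta^l\bigl(\psi_i\cdot E_\eta\circ\Psi_\eta\bigr)
\ \text{ is a finite sum of terms }\
\cD\bigl[(\partial_\eta^{l'}E_\eta)\circ\Psi_\eta\bigr],
\end{equation}
where $\cD$ has order at most $l-l'$ and coefficients supported in
$\operatorname{supp}\psi_i$. With $\Psi_\eta=R_\eta$, this bounds the
derivatives of $\psi_0\cdot F\circ R_\eta$. The term $\psi_0F^f_\eta$ is bounded
directly by G2. For the other terms we take $\Psi_\eta=H_\eta$.

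For $P_\eta F$ we have $E_\eta=\chi_j^\pm\cdot F\circ G_\eta^\pm\circ S_\eta$.
By the chain rule, $\partial_\eta^{l'}E_\eta$ is a sum of terms
$w\cdot(\partial^bF)\circ G_\eta^\pm\circ S_\eta$ with $|b|\le l'$. Here $w$ is
$\chi_j^\pm$ times a product of $\eta$-derivatives of the components of
$G_\eta^\pm\circ S_\eta$, of total order $l'$. Each $\eta$-derivative of
$|x|^\alpha$ or $|x|^\beta$ costs a factor $|\log|x||$, while $x\partial_x$
costs a bounded factor. So $w$ is a weight of level $j$ and size $Cj^3$. By
Lemma \ref{sing}(a) and (\ref{diff}), the terms of (\ref{move}) have
$\cB_{p-l}$ norm at most $Cj^3e^{-cj}\|F\|_p$, which is summable.

For the induced observable, write $F_\eta^f=\hat E_\eta\circ H_\eta$ on $V_i$.
Split the orbit where it crosses the planes $\xi_3=1$ and $\xi_1=\pm1$ used to
construct $H_\eta$ and $G^\pm_\eta$ in Section \ref{PG}. By (\ref{lin}), for
$\pm x>0$,
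\[
\hat E_\eta=E_\eta^{\rm in}+E_\eta^{\rm out}\circ S_\eta
-\frac{\log|x|}{\sigma_1}\int_0^1
\tilde f_\eta\bigl(\pm|x|^{1-s},|x|^{\beta s}y,|x|^{\alpha s}\bigr)\,ds .
\]
Here $\tilde f_\eta$ is $f$ in the coordinates $\xi$, and
$E_\eta^{\rm in},E_\eta^{\rm out}$ are integrals over orbit segments of bounded
duration. For $r\le10$, all three have joint $C^r$ norm at most $C\|f\|_{C^r}$.
Hence
\begin{equation}\label{logb}
|(x\partial_x)^a\partial_y^b\partial_\eta^{l'}\hat E_\eta|\le
C\,|\log|x||^{1+l'}\|f\|_{C^{a+b+l'}},\qquad a+b+l'\le10 .
\end{equation}
Use (\ref{move}) with $E_\eta=\chi_j^\pm\hat E_\eta$, and Lemma \ref{sing}(b)
with $p-l'$ in place of $p$. This gives the summable bound
$Cj^4e^{-j}\|f\|_{C^p}$.
\end{proof}

The transition operator of the chain $z_{n+1}=R_{\eta_n}(z_n)$ and the averaged
observable are the Bochner integrals
\[
P_\lambda F=\int P_\eta F\,d\lambda(\eta),\qquad
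F_\lambda^f=\int F_\eta^f\,d\lambda(\eta).
\]
By averaging, Proposition \ref{LY} holds for $P_\lambda^n$.

\section{The invariant measures}

Fix a probability density $h\in C_c^\infty(\cO)$. By (\ref{fub}),
$\fm(F)=\int Fh\,dz$ is bounded on $\cB_0$. Put $[F]_p=\|F-\fm(F)\|_p$. This is
an equivalent norm on the quotient $\cB_p/\R$ by the constants.

\subsection{The unperturbed chain}

\begin{lemma}\label{erg}
Let $\mathcal A_n=\frac1n\sum_{k=2}^{n+1}P_0^k$. There is a sequence
$\epsilon_n\to0$ such that $[\mathcal A_nF]_0\le\epsilon_n[F]_1$ for all
$F\in\cB_1$.
\end{lemma}

\begin{proof}
We first transfer L2 to the section. Let $F$ be continuous and vanish near
$\partial\cM$. Let $b\ge0$ be a bump function of integral one, positive at $0$
and supported close to $0$. Define $f(\Phi_0^tz)=F(z)b(t)$ in a thin flow box
around $\cM$, and $f=0$ elsewhere. By L2, for almost every $z\in\cO$, the sum of
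$F$ over the returns up to time $T$, divided by $T$, tends to $\mu_0(f)$. Here
we use that the basin of $\mu_0$ is flow invariant, and hence has full area in
$\cO$. If $F=1$ on $\overline\cO$, the limit is positive, since $\mu_0$ has
support $\Lambda$. Taking ratios, we see that for every continuous $F$ the
Birkhoff averages of $F$ under $R_0$ converge almost everywhere on $\cO$ to a
constant $\bar F$.

Next we regularize. Take $\zeta\in C_c^\infty(\cO)$ equal to $1$ on $\cO^-$, and
for small $\delta$ put $M_\delta F=\zeta\cdot(F*\varrho_\delta)$. By
(\ref{fub}), $\|M_\delta F\|_{C^1}\le C_\delta\|F\|_0$. On a strictly
admissible curve, $\langle M_\delta F-F,\varphi\rangle_\gamma^0$ is an average,
over $|z|\le\delta$ and $t\in[0,1]$, of the integrals
\[
\int z\cdot\nabla F(\gamma(s)+tz)\,\varphi(s)\,ds .
\]
By Lemma \ref{curves}(c), and Lemma \ref{smooth} for a translation, each of
these is at most $C\delta\|F\|_1|\varphi|_4$ in absolute value. Proposition
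\ref{transport} therefore gives
\begin{equation}\label{moll}
\|P_0(F-M_\delta F)\|_0\le C\delta\|F\|_1 .
\end{equation}

Let $\|F\|_1\le1$, and put $F'=M_\delta F$ and
$F_n=\frac1n\sum_{k=1}^nP_0^kF'-\overline{F'}$. By (\ref{moll}) and Proposition
\ref{LY},
\[
[\mathcal A_nF]_0\le C\delta+C\|P_0F_n\|_0,\qquad\|F_n\|_1\le C_\delta .
\]
Apply (\ref{moll}) to $F_n$ with a second radius $\delta'$. By Remark
\ref{repr}, $M_{\delta'}F_n$ is computed by ordinary convolution, so
\[
\|P_0F_n\|_0\le C_\delta\,\delta'+C_{\delta'}\|F_n\|_{L^1(\cO)} .
\]
For each $F'$, the last norm tends to zero by dominated convergence. The
convergence is uniform in $F$, because the functions $F'$ form a relatively
compact set for the sup norm. Let $n\to\infty$, then $\delta'\to0$, and then
$\delta\to0$.
\end{proof}

\subsection{The perturbed chain}

\begin{proposition}\label{poisson}
If $\varepsilon_0$ is small enough, then for every $\lambda$ there are a linear
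functional $\nu_\lambda$ on $\cB_0$ and an operator $\cG_\lambda$ on
$\cB_1,\cB_2,\cB_3$, with norms bounded independently of $\lambda$, such that
$\nu_\lambda(1)=1$, $\nu_\lambda\circ P_\lambda=\nu_\lambda$ and
\begin{equation}\label{Peq}
F=\nu_\lambda(F)+(1-P_\lambda)\cG_\lambda F,\qquad F\in\cB_p,\ 1\le p\le3 .
\end{equation}
\end{proposition}

\begin{proof}
Let $F\in\cB_p$ and $E=(1-P_\lambda)F$. The powers of $P_\lambda$ are uniformly
bounded, so $[F-P_\lambda^kF]_p\le Ck[E]_p$. Proposition \ref{LY}, for one large
fixed power, then gives
\[
[F]_p\le C[E]_p+C[F]_0 .
\]
By Proposition \ref{param} and telescoping,
$[(P_\lambda^k-P_0^k)F]_0\le Ck\varepsilon_0[F]_1$. Average the identity
$F=(F-P_\lambda^kF)+(P_\lambda^k-P_0^k)F+P_0^kF$ over $2\le k\le n+1$. Lemma
\ref{erg} gives
\[
[F]_0\le Cn[E]_p+C(n\varepsilon_0+\epsilon_n)[F]_p .
\]
Choosing first $n$ large and then $\varepsilon_0$ small, we obtain
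\[
[F]_p\le C[(1-P_\lambda)F]_p .
\]

On $\cB_p/\R$, the operator $s-P_\lambda$ is invertible for $s>1$, by power
boundedness. The last inequality bounds its inverse uniformly as
$s\downarrow1$. Hence $1-P_\lambda$ is invertible on $\cB_p/\R$, with a uniform
bound. Thus (\ref{Peq}) has a unique solution
$(\nu_\lambda(F),\cG_\lambda F)\in\R\times\cB_p$ with $\fm(\cG_\lambda F)=0$.
By uniqueness, the solutions for different $p$ agree.

Finally, (\ref{Peq}) implies
$\nu_\lambda(F)=\lim_n\frac1n\sum_{k<n}\fm(P_\lambda^kF)$. So $\nu_\lambda$ is
invariant and $|\nu_\lambda(F)|\le C\|F\|_0$, and it extends to $\cB_0$.
\end{proof}

Write (\ref{Peq}) for $\lambda'$ and apply $\nu_\lambda$. This gives the
identity
\begin{equation}\label{res}
\nu_\lambda(F)=\nu_{\lambda'}(F)+
\nu_\lambda\bigl((P_\lambda-P_{\lambda'})\cG_{\lambda'}F\bigr),
\qquad F\in\cB_1 .
\end{equation}

\part{The process in continuous time}

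\section{The physical measure of the process}

\begin{proposition}\label{LLN}
Statement (i) of Theorem \ref{main} holds. Moreover,
$\nu_\lambda(F_\lambda^1)\ge\tau_*$ and
\begin{equation}\label{mu}
\mu_\lambda(f)=\frac{\nu_\lambda(F_\lambda^f)}{\nu_\lambda(F_\lambda^1)},
\qquad f\in C^\infty .
\end{equation}
\end{proposition}

\begin{proof}
Let $z_0$ be independent of the noise, with an arbitrary density in
$C_c^\infty(\cO)$, and let $\fm'$ be integration against this density. Each
$\Gamma_\eta$ is null in $\cO$ and each $R_\eta$ is a local diffeomorphism, so
$z_{n+1}=R_{\eta_n}(z_n)$ is almost surely defined for all $n$. Fix a smooth
$f\ge0$, and put
\[
a=\nu_\lambda(F_\lambda^f),\qquad X_n=F_{\eta_n}^f(z_n)-a .
\]
In this proof constants may depend on $f$ and $\fm'$.

By (\ref{logb}) and Lemma \ref{sing}(b), the functions $(F_\eta^f-a)^2$ are
bounded in $\cB_0$. So $\sup_n\mathbb EX_n^2<\infty$. By (\ref{logb}) again,
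$\chi_j^\pm(\hat E_\eta-a)$ is a weight of level $j$ and size $Cj$. By Lemma
\ref{sing}(a), the operator
\[
QF=\int(F_\eta^f-a)\cdot F\circ R_\eta\;d\lambda(\eta)
\]
is therefore bounded on $\cB_0$. Independence and Remark \ref{repr} give
\[
\mathbb E[X_nX_{n+k}]=
\fm'\bigl(P_\lambda^nQP_\lambda^{k-1}(F_\lambda^f-a)\bigr),\qquad k\ge1 .
\]
By (\ref{Peq}), the sum over $k$ telescopes:
\[
\Bigl|\sum_{k=1}^{r}\mathbb E[X_nX_{n+k}]\Bigr|=
\bigl|\fm'\bigl(P_\lambda^nQ(1-P_\lambda^r)\cG_\lambda F_\lambda^f\bigr)\bigr|
\le C .
\]
Hence $\mathbb E(X_0+\dots+X_{n-1})^2\le Cn$. By Chebyshev's inequality and the
Borel--Cantelli lemma,
\[
\frac1n\sum_{k<n}F_{\eta_k}^f(z_k)\longrightarrow a
\]
almost surely along the squares. The summands are nonnegative, so the
convergence holds along all integers.

For $f=1$ this says that the time of the $n$th return, divided by $n$, tends to
$\nu_\lambda(F_\lambda^1)$. This number is therefore at least $\tau_*$.
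Enclosing $T$ between consecutive return times, we see that the time average of
$f$ tends to the ratio in (\ref{mu}). By linearity the same holds for every
smooth $f$. Now use a countable dense set of observables, and countably many
densities whose positivity sets cover $\cO$. The empirical measures then
converge weakly, almost surely and for almost every starting point in $\cO$, to
a probability measure $\mu_\lambda$ satisfying (\ref{mu}).

Finally, for each $\eta_0$ the first hitting map $U\to\cO$ is defined almost
everywhere, by G1. Off $\cM$ it is a submersion, so preimages of null sets are
null. Fubini's theorem gives (i).
\end{proof}

By L2, $\mu_{\delta_0}=\mu_0$.

\section{Stochastic stability of the unperturbed physical measure}

\subsection{Proof of Theorem \ref{main}}

It remains to prove (ii) and (iii). By approximation it suffices to treat
$f\in C^\infty$. By (\ref{res}),
\begin{equation}\label{key}
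\nu_\lambda(F_\lambda^f)-\nu_{\lambda'}(F_{\lambda'}^f)=
\int\nu_\lambda\bigl(F_\eta^f+P_\eta\cG_{\lambda'}F_{\lambda'}^f\bigr)\,
d(\lambda-\lambda')(\eta).
\end{equation}
By Propositions \ref{param} and \ref{poisson} with $p=1$, the integrand is
Lipschitz in $\eta$ with constant $C\|f\|_{C^1}$. So (\ref{key}) is at most
$C\|f\|_{C^1}\mathbf W(\lambda,\lambda')$ in absolute value. Applying this to
$f$ and to $1$ in (\ref{mu}) proves (ii).

For (iii), write $\nu_0=\nu_{\delta_0}$, $\cG=\cG_{\delta_0}$ and
$\bar\tau=\nu_0(F_0^1)$, and put
\[
Z^f(\eta)=F_\eta^f+P_\eta\cG F_0^f .
\]
For $l\le3$, this map is $C^l$ with values in $\cB_{3-l}$, with derivatives
bounded by $C\|f\|_{C^3}$. Let $Z_i^f\in\cB_2$ and $Z_{ij}^f\in\cB_1$ be its
first and second partial derivatives at $0$. Let
$P'_j=\partial P_\eta/\partial\eta^j$ at $0$, and $e_l=\int|\eta|^ld\lambda$.
Normalize $\|f\|_{C^3}\le1$.

Take $\lambda'=\delta_0$ in (\ref{key}). Taylor's formula in $\cB_0$ gives
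\[
\nu_\lambda(F_\lambda^f)=\nu_0(F_0^f)+\sum_im_i\nu_\lambda(Z_i^f)
+\frac12\sum_{i,j}m_{ij}\nu_\lambda(Z_{ij}^f)+O(e_3).
\]
Since $\cG Z_i^f\in\cB_2$, (\ref{res}) and Taylor's formula give
\[
\nu_\lambda(Z_i^f)=\nu_0(Z_i^f)+\sum_jm_j\nu_\lambda(P'_j\cG Z_i^f)+O(e_2).
\]
The elements $Z_{ij}^f$ and $P'_j\cG Z_i^f$ are bounded in $\cB_1$. By
(\ref{res}), on these elements we may replace $\nu_\lambda$ by $\nu_0$ with an
error $O(e_1)$. By H\"older's inequality, $e_1^3\le e_1e_2\le e_3$. Therefore
\begin{multline*}
\nu_\lambda(F_\lambda^f)=\nu_0(F_0^f)+\sum_im_i\nu_0(Z_i^f)\\
+\sum_{i,j}\Bigl(\tfrac12m_{ij}\nu_0(Z_{ij}^f)
+m_im_j\nu_0(P'_j\cG Z_i^f)\Bigr)+O(e_3).
\end{multline*}

Apply this to $1$ and to $\hat f=f-\mu_0(f)$, for which
$\nu_0(F_0^{\hat f})=0$. Dividing as in (\ref{mu}), we obtain (iii) with
\begin{equation}\label{coef}
\begin{gathered}
\mathcal R_i(f)=\frac{\nu_0(Z_i^{\hat f})}{\bar\tau},\qquad
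\mathcal S_{ij}(f)=\frac{\nu_0(Z_{ij}^{\hat f})}{2\bar\tau},\\
\mathcal T_{ij}(f)=
\frac{\nu_0(P'_j\cG Z_i^{\hat f})-\mathcal R_i(f)\,\nu_0(Z_j^1)}{\bar\tau}.
\end{gathered}
\end{equation}
These functionals are bounded by $C\|f\|_{C^3}$, so they extend to $C^3$.
\qed

\subsection{Proof of Corollary \ref{LR}}

The Lipschitz bound is (ii) for Dirac masses. The proof of (iii) used only
(\ref{mu}) and Propositions \ref{param} and \ref{poisson}, which are uniform in
the parameter. It can therefore be centred at any small $\eta$ in place of $0$.
This gives polynomials $\pi_\eta$ of degree at most two such that
\[
|\mu_{\eta'}(f)-\pi_\eta(\eta')|\le C\|f\|_{C^3}|\eta'-\eta|^3 .
\]
Let $\eta,\eta'$ be near $0$ and put $r=|\eta-\eta'|$. Then
$\pi_\eta-\pi_{\eta'}=O(r^3)$ on the ball of radius $r$ about $\eta$. All norms
on quadratic polynomials are equivalent. After rescaling, this shows that the
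first and second derivatives of $\pi_\eta-\pi_{\eta'}$ on that ball are $O(r^2)$
and $O(r)$. Hence $\mu_\eta(f)$ has derivative $D\pi_\eta(\eta)$ and second
derivative $D^2\pi_\eta$, and the latter is Lipschitz in $\eta$.
\qed

\subsection{Constant additive forcing and optimality of the rates}\label{CF}

Let $\phi_\eta=\phi_0+\eta H$ with $|H|=1$, and $f=\langle\phi_0,H\rangle$. Along
the flow of $\phi_\eta$, the function $f+\eta$ is the time derivative of the
bounded function $\langle Y,H\rangle$. So $\mu_\eta(f)=-\eta$ and
$\mathcal R_1(f)=-1$. For every noise law we get
\[
\mu_\lambda(f)-\mu_0(f)=-\int\eta\,d\lambda+O\Bigl(\int\eta^2d\lambda\Bigr).
\]
Thus the rate $O(\varepsilon)$ cannot be improved.

For centred noise, take $\phi_\eta=(1+\eta Y_3)\phi_0$ and
$\lambda=\frac12(\delta_\varepsilon+\delta_{-\varepsilon})$. Then $R_\eta=R_0$.
By (\ref{mu}), $\mu_\lambda$ is proportional to
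$(1-\varepsilon^2Y_3^2)^{-1}\mu_0$. For $f=Y_3^2$ this gives
\[
\mu_\lambda(f)-\mu_0(f)=\varepsilon^2\operatorname{Var}_{\mu_0}(Y_3^2)
+O(\varepsilon^4).
\]
The variance is positive, since $Y_3^2$ is not constant on $\Lambda$. So the
rate $O(\varepsilon^2)$ is also optimal.

In this second example $\mu_\lambda(\Lambda)=1$, while trajectories starting
outside $\Lambda$ never enter it. Since $\operatorname{div}\phi_0<0$, the set
$\Lambda$ has zero volume. Hence (i) fails for $f=\mathbf 1_\Lambda$.

\part{Appendix}

\section{The Poincar\'e section $\cM$}\label{PS}

Tucker \cite{Tu} constructs the attractor from a compact set in the part of the
plane $Y_3=27$ which the flow crosses downwards. Apart from its intersection
with the local stable manifold of the origin, this set is mapped into its own
interior by the return map. Every nonstationary orbit of $\Lambda$ meets the
set, and it contains all downward crossings of the plane by such orbits. A thin
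compact neighborhood of this set in the plane, with smooth boundary, is
therefore a Poincar\'e section in our sense. Our definition excludes surfaces
passing through the equilibrium, such as the second example in the appendix of
\cite{GV}.

\section{Proof of Proposition \ref{geom}}\label{PG}

\emph{The singular charts.} By domination, in the coordinates (\ref{lin}) the
space $E^s(0)$ is the $\xi_2$-axis and $E^{cu}(0)$ is the $\xi_1\xi_3$-plane.
Since $\phi_0\in E^{cu}$ and $E^{cu}$ is continuous, $\Lambda$ meets the local
$\xi_2$-axis only at $0$.

Let $z\in K\cap\Gamma_0$. By transversality its $\omega$-limit set misses $\cM$,
and so equals $\{0\}$. Its orbit therefore eventually lies in
$\{\xi_1=0,\ \xi_3\ne0\}$. After a diagonal rescaling of $\xi$, we may assume
that the cube $[-2,2]^3$ lies in the chart and misses $\cM$, and that the orbit
crosses $\xi_3=1$ at a point with $|\xi_2|<1$. Let $H_\eta$ be the flow holonomy
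from a neighborhood of $z$ to this plane, with $(x,y)=(\xi_1,\xi_2)$.

The points $(\pm1,0,0)$ lie on the unstable manifold of the origin, hence in
$\Lambda$. Their backward orbits stay in the cube, so their forward orbits reach
$K$. Let $G_\eta^\pm$ be the first hitting maps to $\cM$ from neighborhoods of
these points in the planes $\xi_1=\pm1$, with $(u,v)=(\xi_3,\xi_2)$. By
(\ref{lin}), the passage from $\xi_3=1$ to $\xi_1=\pm1$ is $S_\eta$. This gives
G3 near $z$.

Near a point of $K\setminus\Gamma_0$, the first return is smooth in the point
and $\eta$, because $\Lambda\cap\partial\cM=\emptyset$. In particular
$K\cap\Gamma_0$ is compact.

\emph{The metric and the cones.} For small $b>0$, L1 shows that
\[
|v|'=\int_0^\infty e^{bt}|D\Phi_0^tv|\,dt,\qquad
|\omega|'=\int_0^\infty e^{bt}|\wedge^2D\Phi_0^{-t}\omega|\,dt
\]
are continuous norms on $E^s$ and on $\wedge^2E^{cu}$. In time $t\ge0$, the flow
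contracts the first and expands the second by a factor at least $e^{bt}$.

On $K$ consider the transverse lines
\[
e^u=E^{cu}\cap T\cM,\qquad e^s=(E^s\oplus\R\phi_0)\cap T\cM .
\]
Give $v\in e^u$ the norm $|v\wedge\phi_0|'$, give $v\in e^s$ the norm
$|\cdot|'$ of its $E^s$ component, and declare the two lines orthogonal. We have
$DR_0v-D\Phi_0^{\tau_0}v\in\R\phi_0$. So on $K\setminus\Gamma_0$ the map $DR_0$
preserves both lines. With $\theta_0=e^{-b\tau_*}$, it multiplies lengths by at
least $\theta_0^{-1}$ on $e^u$ and by at most $\theta_0$ on $e^s$.

Choose $a>0$ and $\theta$ with $\theta_0\sqrt{1+a^2}<\theta<1$. Let $\cC$ and
$\cC^-$ be the cones about $e^u$ of slopes $a$ and $\theta_0a$. A unit vector of
$\cC$ has an image of slope at most $\theta_0^2a$, and both $J^{-1}$ and
$|\det DR_0|/J$ are at most $\theta_0\sqrt{1+a^2}$. So the three conditions in
G4 hold on $K\setminus\Gamma_0$ with a uniform margin. Extend the cones
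continuously to a neighborhood of $K$, and replace the metric by a close smooth
one. The margin persists.

\emph{Hyperbolicity near the singular curve.} At $z\in K\cap\Gamma_0$, the
vectors of $E^s\oplus\R\phi_0$ tend to zero under the flow. Hence $DH_0$ sends
$e^s(z)$ to the $y$-axis. The slopes of $DH_\eta\cC$ are therefore bounded near
$z$. From the formula for $S_\eta$, the image of a vector of bounded slope has
slope $O(|x|^{\beta-\alpha})$, and
\[
J\ge C^{-1}|x|^{\alpha-1},\qquad|\det DR_\eta|/J\le C|x|^\beta .
\]
Along the $\xi_1$-axis, $E^{cu}$ is the $\xi_1\xi_3$-plane. Indeed, any other
plane containing that axis tends to the $\xi_1\xi_2$-plane in backward time,
which would contradict continuity at $0$. So $DG_0^\pm(0)\partial_u$ spans
$e^u$. It follows that G4 holds on a small neighborhood of $z$ for all small
$\eta$.

Cover $K\cap\Gamma_0$ by finitely many such neighborhoods $V_1,\dots,V_L$. The
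rest of $K$ is a compact subset of $K\setminus\Gamma_0$. By continuity, G2 and
G4 hold on a neighborhood $V_0$ of it for small $\eta$.

\emph{The trapping region.} Let $U_0$ be a small open neighborhood of $\Lambda$
with compact closure in its basin of attraction, such that
$\overline U_0\cap\cM\subset\bigcup V_i$. Take a smooth $g\ge0$ that vanishes
near $\Lambda$ and is positive outside $U_0$. The function
\[
\ell=\int_0^\infty e^t\,g\circ\Phi_0^t\,dt
\]
is smooth on the basin, since locally the integrand vanishes for large $t$. It
vanishes on $\Lambda$ and satisfies $\phi_0\cdot\nabla\ell\le-\ell$.

Fix $0<\ell_0<\min_{\partial U_0}\ell$ and put $U=U_0\cap\{\ell<\ell_0\}$. For
small $\eta$ we have $\phi_\eta\cdot\nabla\ell\le-\ell+\ell_0/2$ on
$\overline U_0$. So $U$ is forward invariant. After time $\tau_*$, every orbit
lies in the compact set
$\overline U_0\cap\{\ell\le\ell_0(1+e^{-\tau_*})/2\}\subset U$. Let $\cO^-$ be
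the intersection of this set with $\cM$.

Finally, fix a small open neighborhood $\mathcal Q$ of the origin inside the
linearizing chart. Every point of the compact set $\Lambda\setminus\mathcal Q$
crosses the interior of $\cM$ within a bounded positive or negative time. If
$U_0$ and $\varepsilon_0$ are small, the same holds for every point of
$\overline U\setminus\mathcal Q$ under $\phi_\eta$. So a forward orbit in $U$
that avoids $\cM$ has its $\omega$-limit set in $\mathcal Q$. By (\ref{lin}), it
lies on the stable manifold of the equilibrium, which has zero volume. This
completes the proof of G1.
\qed

\begin{thebibliography}{GMPV}

\bibitem[AB1]{AB1}Alves J. F., Bahsoun W. \emph{Impulsive Lorenz semiflows:
physical measures, statistical stability and entropy stability}
arXiv:2403.10909.

\bibitem[AB2]{AB2}Alves J. F., Bahsoun W. \emph{Linear response for
skew-product maps with contracting fibres} arXiv:2602.02317.

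\bibitem[AM]{AM}Ara\'ujo V., Melbourne I. \emph{Existence and smoothness of the
stable foliation for sectional hyperbolic attractors} Bull. London Math. Soc.
\textbf{49}, 351--367 (2017).

\bibitem[AP]{AP}Ara\'ujo V., Pacifico M. J. \emph{Three-dimensional flows}
Springer (2010).

\bibitem[APPV]{APPV}Ara\'ujo V., Pacifico M. J., Pujals E. R., Viana M.
\emph{Singular-hyperbolic attractors are chaotic} Trans. Amer. Math. Soc.
\textbf{361} (2009).

\bibitem[AS]{AS}Alves J. F., Soufi M. \emph{Statistical stability of geometric
Lorenz attractors} Fund. Math. \textbf{224}, 219--231 (2014).

\bibitem[Ba]{Ba}Baladi V. \emph{Linear response, or else} Proc. ICM Seoul
(2014), arXiv:1408.2937.

\bibitem[BG]{BG}Bahsoun W., Galatolo S. \emph{Linear response due to
singularities} Nonlinearity \textbf{37} (2024), arXiv:2301.02301.

\bibitem[BL]{BL}Butterley O., Liverani C. \emph{Smooth Anosov flows:
correlation spectra and stability} J. Mod. Dyn. \textbf{1}, 301--322 (2007).

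\bibitem[BMR]{BMR}Bahsoun W., Melbourne I., Ruziboev M. \emph{Variance
continuity for Lorenz flows} arXiv:1812.08998.

\bibitem[BR]{BR}Bahsoun W., Ruziboev M. \emph{On the statistical stability of
Lorenz attractors with a $C^{1+\alpha}$ stable foliation} Ergodic Theory Dynam.
Systems \textbf{39}, 3169--3184 (2019).

\bibitem[BRS]{BRS}Bahsoun W., Ruziboev M., Saussol B. \emph{Linear response for
random dynamical systems} Adv. Math. \textbf{364}, 107011 (2020).

\bibitem[Ca]{Ca}Canestrari G. \emph{On linear response for discontinuous
perturbations of smooth endomorphisms} arXiv:2411.16628.

\bibitem[CMP]{CMP}Corti S., Molteni F., Palmer T. N. \emph{Signature of recent
climate change in frequencies of natural atmospheric circulation regimes}
Nature \textbf{398}, 799--802 (1999).

\bibitem[Do]{Do}Dolgopyat D. \emph{On differentiability of SRB states for
partially hyperbolic systems} Invent. Math. \textbf{155}, 389--449 (2004).

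\bibitem[GaL]{GaL}Galatolo S., Lucena R. \emph{Spectral gap and quantitative
statistical stability for systems with contracting fibers and Lorenz-like maps}
Discrete Contin. Dyn. Syst. \textbf{40}, 1309--1360 (2020).

\bibitem[Gi]{Gi}Gianfelice M. \emph{Stochastic and statistical stability of the
classical Lorenz flow under perturbations modeling anthropogenic type forcing}
arXiv:2301.06552.

\bibitem[GMPV]{GMPV}Gianfelice M., Maimone F., Pelino V., Vaienti S. \emph{On
the recurrence and robust properties of the Lorenz'63 model} Commun. Math. Phys.
\textbf{313}, 745--779 (2012).

\bibitem[GoL]{GoL}Gou\"ezel S., Liverani C. \emph{Banach spaces adapted to
Anosov systems} Ergodic Theory Dynam. Systems \textbf{26}, 189--217 (2006).

\bibitem[GV]{GV}Gianfelice M., Vaienti S. \emph{Stochastic stability of the
classical Lorenz flow under impulsive type forcing} arXiv:1806.04737.

\bibitem[IY]{IY}Ilyashenko Yu. S., Yakovenko S. Yu. \emph{Finitely-smooth normal
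forms of local families of diffeomorphisms and vector fields} Russian Math.
Surveys \textbf{46} n.1, 1--43 (1991).

\bibitem[Ki]{Ki}Kifer Y. \emph{Random Perturbations of Dynamical Systems}
Birkh\"auser (1988).

\bibitem[KL]{KL}Keller G., Liverani C. \emph{Stability of the spectrum for
transfer operators} Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{28},
141--152 (1999).

\bibitem[Lo]{Lo}Lorenz E. N. \emph{Deterministic nonperiodic flow} J. Atmos.
Sci. \textbf{20}, 130--141 (1963).

\bibitem[LS]{LS}de Lima A., Smania D. \emph{Central limit theorem for the
modulus of continuity of averages of observables on transversal families of
piecewise expanding unimodal maps} arXiv:1503.01423.

\bibitem[Lu]{Lu}Lucarini V. \emph{Evidence of dispersion relations for the
nonlinear response of the Lorenz 63 system} J. Stat. Phys. \textbf{134},
381--400 (2009).

\bibitem[Me]{Me}Metzger R. J. \emph{Stochastic stability for contracting Lorenz
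maps and flows} Commun. Math. Phys. \textbf{212}, 277--296 (2000).

\bibitem[MPP]{MPP}Morales C. A., Pacifico M. J., Pujals E. R. \emph{Robust
transitive singular sets for 3-flows are partially hyperbolic attractors or
repellers} Ann. of Math. \textbf{160}, 375--432 (2004).

\bibitem[Ol]{Ol}Oltiboev D. \emph{Linear response for systems with a cusp}
Chaos Solitons Fractals \textbf{200}, 116944 (2025).

\bibitem[ORR]{ORR}Oltiboev D., Rakhimov K., Ruziboev M. \emph{Linear response
for random systems with a cusp} arXiv:2608.26969.

\bibitem[Pa]{Pa}Palmer T. N. \emph{A nonlinear dynamical perspective on climate
prediction} J. Climate \textbf{12}, 575--591 (1999).

\bibitem[Re]{Re}Reick C. H. \emph{Linear response of the Lorenz system} Phys.
Rev. E \textbf{66}, 036103 (2002).

\bibitem[Ru]{Ru}Ruelle D. \emph{Differentiation of SRB states} Commun. Math.
Phys. \textbf{187}, 227--241 (1997).

\bibitem[Tu]{Tu}Tucker W. \emph{A rigorous ODE solver and Smale's 14th problem}
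Found. Comput. Math. \textbf{2}, 53--117 (2002).

\end{thebibliography}
\end{document}
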